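# Only finitely many one-cusped hyperbolic 3-manifolds have more than six exceptional fillings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a one-cusped orientable hyperbolic 3-manifold with two exceptional slopes at distance at least 5 has volume less than 10. It follows that all but finitely many such manifolds are fillings of the Whitehead sister link, and that only finitely many one-cusped manifolds have more than six exceptional slopes. The latter statement is sharp, and it settles a conjecture recorded by Agol. The proof combines a Gauss–Bonnet inequality for the surfaces equidistant from a cusp with a refinement of the 6-theorem.

## 1. Introduction

All 3-manifolds are orientable. A *one-cusped manifold* is a compact 3-manifold $M$ whose boundary is a torus and whose interior has a complete hyperbolic metric of finite volume. A slope $s$ is *exceptional* if the Dehn filling $M(s)$ is not hyperbolic. Write $e(M)$ for the number of exceptional slopes. Write $\Delta(M)$ for the largest distance (geometric intersection number) between two of them, with $\Delta(M)=0$ if $e(M)\le1$.

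### Previous results

* Agol [Ag2] proved that only finitely many $M$ have $\Delta(M)\ge6$, hence only finitely many have $e(M)\ge9$, and that an algorithm finds them.
* Lackenby and Meyerhoff [LM] proved that $e(M)\le10$ and $\Delta(M)\le8$ for every $M$.
* Gabai, Haraway, Meyerhoff, N. Thurston and Yarmola [GHMTY] proved that the figure-eight knot exterior is the only $M$ with $e(M)\ge9$. See also Crawford [Cr].
* Gordon and Wu [GW] classified pairs of *toroidal* slopes at distance 4 or 5. They also classified all exceptional pairs at distance at least 4 on manifolds with more than one boundary component.

Eleven manifolds with $e(M)\ge7$ are known, and they are conjectured to be the only ones [Go, Du]. The conjecture that there are only finitely many is stated in the introduction of [Ag2], with reference to [Ki, Problem 1.77]. To my knowledge, finiteness was open even for $e(M)=8$. In the last section of [Ag2], Agol also asks for the manifolds with $\Delta(M)\ge5$, and notes that this does not seem feasible by his method.

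### New results

**Theorem A.** *If $M$ is one-cusped and $\operatorname{vol}(M)\ge10$, then $\Delta(M)\le4$ and $e(M)\le6$.*

Let $W'$ be the exterior of the Whitehead sister link, that is, of the $(-2,3,8)$ pretzel link.

**Theorem B.**

1. *All but finitely many one-cusped manifolds with $\Delta(M)\ge5$ are Dehn fillings of $W'$.*
2. *Only finitely many one-cusped manifolds have $e(M)\ge7$, and there is an algorithm that lists them.*

Both thresholds are optimal, by [MP, Theorems 1.2 and 1.3]. Infinitely many fillings of $W'$ have $e(M)=6$ and $\Delta(M)=5$. Infinitely many fillings of the two-bridge link $3/10$ have $\Delta(M)=4$ and volume greater than $\operatorname{vol}(W')$. We do not determine the finite lists in Theorem B.

Theorem A follows from two estimates. The first is an explicit form of [Ag2, Theorem 3.2], whose proof uses the density theorem for Kleinian groups and a limiting argument.

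**Theorem C.** *Let $N$ be a complete hyperbolic 3-manifold with non-abelian fundamental group. If $N$ has a maximal rank-two horocusp of volume $\pi-\varepsilon$ with $\varepsilon>0$, then*
$$\operatorname{vol}(N)\le\pi\Big(1+\log\frac{\pi}{2\varepsilon}\Big).$$

The second refines the 6-theorem of Agol and Lackenby [Ag1, La]. It involves the parameter $e_2\ge1$, which measures the second shortest orthogeodesic from the maximal cusp to itself (see §2).

**Theorem D.** *Let $M$ be one-cusped, let $k=\lceil\operatorname{vol}(M)/\pi\rceil$, and let $1\le x\le\min(e_2,2)$. The length of every exceptional slope $s$ on the maximal cusp satisfies*
$$\ell(s)\le4+\frac2{x^2}+\frac{4\delta(x)}k,\qquad\text{where}\quad\delta(x)=x+\frac2x-2-\frac1{x^2}.$$

A different refinement in terms of $e_2$ is [LM, Theorem 4.1]. At $e_2=\sqrt2$ it gives $4\sqrt2\approx5.66$, whereas Theorem D gives less than $5+1.32/k$. To exclude distance 5 at cusp area $2\pi$, one needs a bound below $\sqrt{10\pi}\approx5.605$.

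The two estimates complement each other. For a manifold of large volume, the cusp area is at least nearly $2\pi$, and it is considerably larger if $e_2$ is close to 1. If $e_2$ is not close to 1, exceptional slopes are short.

We use the geometrization theorem. The proofs of Theorems A, C and D need no computer calculation.

## 2. Horoballs and necklaces

Let $N=\mathbb H^3/\Gamma$, with $\Gamma$ non-abelian, and fix a maximal rank-two horocusp. Its lifts form a $\Gamma$-orbit $\mathcal B$ of horoballs with disjoint interiors. Use upper half-space coordinates $(z,y)\in\mathbb C\times(0,\infty)$ in which $B_\infty=\{y\ge1\}$ belongs to $\mathcal B$. Let $P$ be its stabilizer, let $T=\mathbb C/P$, and let $A=\operatorname{area}(T)$. The horocusp has volume $A/2$. Slope lengths are measured on $T$, so
$$\Delta(s_1,s_2)\,A\le\ell(s_1)\,\ell(s_2).\tag{1}$$

For distinct $B,B'\in\mathcal B$ put $\lambda(B,B')=e^{d(B,B')/2}\ge1$. A horoball $B\ne B_\infty$ has a centre $c_B\in\mathbb C$ and Euclidean diameter $w_B=\lambda(B,B_\infty)^{-2}$. For two such horoballs,
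$$|c_B-c_{B'}|=\lambda(B,B')\sqrt{w_Bw_{B'}}.\tag{2}$$
Only finitely many $P$-orbits have $w_B$ above a given positive number.

Choose $\gamma\in\Gamma$ with $\gamma B_\infty$ tangent to $B_\infty$. Call an unordered pair of horoballs *short* if it lies in the $\Gamma$-orbit of $\{B_\infty,\gamma B_\infty\}$, and *long* otherwise. Let $e_2$ be the minimum of $\lambda$ over long pairs. Thus $e_2=1$ if there is a second orbit of tangencies.

For any $g\in\Gamma\setminus P$, the horoballs $B$ for which $\{B_\infty,B\}$ lies in the orbit of $\{B_\infty,gB_\infty\}$ form the $P$-orbits of $gB_\infty$ and $g^{-1}B_\infty$. As Adams [Ad] observed, these two orbits are distinct. Otherwise an element of $\Gamma$ would interchange two horoballs and so have a fixed point.

A *necklace with $d$ beads* is a cyclic sequence of $d\ge3$ distinct horoballs in which every consecutive pair is short. We use the following result.

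**Agol's relator bound** [Ag2, Lemma 5.3]. *Suppose that a nontrivial cyclically reduced word in $P*\langle\zeta\rangle$, with $d$ occurrences of $\zeta^{\pm1}$, becomes trivial under $\zeta\mapsto\gamma$. Then $\operatorname{vol}(\mathbb H^3/\langle P,\gamma\rangle)\le\pi(d-2)$.*

**Lemma 2.1.** *If there is a necklace with $d$ beads, then $\operatorname{vol}(N)\le\pi(d-2)$.*

*Proof.* Translate the necklace $B_0,\dots,B_d=B_0$ so that $B_0=B_\infty$. Inductively write $B_i=g_iB_\infty$, where $g_0=1$ and $g_{i+1}=g_ip_i\gamma^{\epsilon_i}$ with $p_i\in P$ and $\epsilon_i=\pm1$. Then $g_d\in P$, and
$$g_d^{-1}p_0\zeta^{\epsilon_0}p_1\zeta^{\epsilon_1}\cdots p_{d-1}\zeta^{\epsilon_{d-1}}$$
is a relator. It is cyclically reduced, since a cancellation would give $B_{i-1}=B_{i+1}$ for some $i$ modulo $d$. Finally, $\mathbb H^3/\langle P,\gamma\rangle$ covers $N$. ∎

## 3. A Gauss–Bonnet inequality

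Define a function on $T$ and its distribution function by
$$f(z)=\sup_{B\ne B_\infty}\big(w_B-|z-c_B|^2\big),\qquad R_v=\{f\le v\}\subset T,\qquad a(v)=\operatorname{area}(R_v),$$
for $v>0$. Thus $R_v$ is the complement of the open discs with centres $c_B$ and radii $\sqrt{w_B-v}$, taken over all $B$ with $w_B>v$. The function $a$ is continuous and nondecreasing, and $a(v)=A$ for $v\ge1$.

The sets $R_v$ are horizontal slices of the Ford domain, which also appear in [La, LM]. We will use the topology of the closed surfaces that these slices form in $N$.

**Proposition 3.1.** *There is a number $u\in[0,1]$ with the following properties.*

*(a) If $u\le v\le v'\le1$ and $v>0$, then $a(v)\le a(v')-2\pi(v'-v)$.*

*(b) Suppose $u>0$. If $b$ is continuous and piecewise $C^1$ on $[u,1]$, with $b\ge a$ and $b(1)=A$, then*
$$\operatorname{vol}(N)\le\frac{b(u)}u+\int_u^1\frac{b'(v)}{2v}\,dv.$$

*Proof.* **Step 1: the level surfaces.** Let $\rho_B$ be the exponential of minus the signed distance to $B$. Explicitly,
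$$\rho_{B_\infty}=y,\qquad\rho_B=\frac{w_B\,y}{|z-c_B|^2+y^2}.$$
The function $\rho=\max_B\rho_B$ descends to $N$. The regions $\{\rho=\rho_B\}$ form a locally finite, $\Gamma$-invariant tessellation of $\mathbb H^3$ by convex polyhedra. The region of $B_\infty$ is $D=\{y^2\ge f(z)\}$, and $N$ is obtained from $D/P$ by pairing faces.

For $0<v<1$ put
$$X_v=\{\rho^2\ge v\}\subset N,\qquad\Sigma_v=\{\rho^2=v\}\subset N.$$
Then $X_v$ is a closed metric neighbourhood of the horocusp, so it is connected. The set $\Sigma_v$ is the image of $R_v\times\{\sqrt v\}$. Integrating over $D/P$ gives
$$\operatorname{area}(\Sigma_v)=\frac{a(v)}v,\qquad\operatorname{vol}(X_v)=\frac A2+\int_v^1\frac{a(\xi)}{2\xi^2}\,d\xi.\tag{3}$$

Call $v$ *regular* if the plane $y=\sqrt v$ misses the vertices of $D$ and is transverse to its edges and faces. Each interval $[\epsilon,1)$ with $\epsilon>0$ contains only finitely many non-regular values.

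Let $v$ be regular, and let $p$ be a point of the preimage of $\Sigma_v$ that lies on a face or edge of the tessellation. The functions $\rho_B$ attaining the maximum at $p$ agree along that face or edge. By transversality, there is a direction at $p$ in which they all strictly increase. Hence $\Sigma_v$ is locally a piecewise smooth graph. It is therefore a closed orientable surface, possibly empty or disconnected, and it bounds $X_v$.

The tangent cone of the surface at $p$ is the boundary of
$$\{\nu:\ d\rho_B(\nu)\le0\text{ for all $B$ attaining the maximum at }p\}.$$
This is a convex polyhedral cone with nonempty interior. The face angles of such a cone add up to at most $2\pi$. So the total angle $\alpha_p$ of $\Sigma_v$ at each of its vertices is at most $2\pi$.

**Step 2: growth of $a$.** For regular $v$, the boundary of $R_v$ consists of finitely many circular arcs or circles. Let $\theta(v)$ be the sum of the angles they subtend at their centres. As $v$ increases, a circle of radius $r=\sqrt{w_B-v}$ shrinks at speed $1/(2r)$. Therefore
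$$a'(v)=\theta(v)/2.$$

Let $S$ be a component of $\Sigma_v$. Its smooth pieces lie on horospheres, so they are flat. Their boundary arcs are concave, with total geodesic curvature $-\theta_S$, where $\theta_S\le\theta(v)$ is the contribution of these arcs to $\theta(v)$. The Gauss–Bonnet theorem gives
$$2\pi\chi(S)=-\theta_S+\sum_p(2\pi-\alpha_p)\ge-\theta(v).$$
Thus $a'(v)\ge2\pi$ whenever $\Sigma_v$ has a component of genus at least two.

Let $u$ be the supremum of the regular values $v$ for which $\Sigma_v$ has no such component. Put $u=0$ if there are no such values. Integrating $a'\ge2\pi$ proves (a).

**Step 3: the volume.** Let $v$ be regular, and suppose that every component $S$ of $\Sigma_v$ is a sphere or a torus. A sphere in $N$ bounds a ball. A compressible torus bounds a solid torus or lies in a ball. An incompressible torus cuts off a product neighbourhood of a rank-two cusp. In every case $S$ bounds a region $W_S$ whose fundamental group has abelian image $\Lambda$ in $\Gamma$.

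Such a region satisfies
$$\operatorname{vol}(W_S)\le\tfrac12\operatorname{area}(S),\tag{4}$$
as in [Ag2, Lemma 5.2]. Indeed, $W_S$ lifts to $\mathbb H^3/\Lambda$, which carries a vector field of norm at most 1 and divergence 2. If $\Lambda$ is trivial or parabolic, take $-y\,\partial_y$ in coordinates where $\Lambda$ fixes $\infty$. If $\Lambda$ is loxodromic, take $\tanh(r)\,\partial_r$, where $r$ is the distance to the axis. The divergence theorem gives (4). In the cusp case, the flux through deep horospherical tori tends to zero.

The image of $\pi_1(X_v)$ contains the non-abelian group $\langle P,\gamma\rangle$. So $X_v$ is not contained in any $W_S$, and it lies on the other side of $S$. Each component of $N\setminus X_v$ is adjacent to some $S$ and therefore lies in $W_S$. By (3) and (4),
$$\operatorname{vol}(N)\le\frac A2+\int_v^1\frac{a(\xi)}{2\xi^2}\,d\xi+\frac{a(v)}{2v}.$$
If $u>0$, this also holds at $v=u$, by continuity. Replace $a$ by $b$ and integrate by parts to obtain (b). ∎

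We will twice use the following inequality, whose left side is maximal at $u=2\eta$:
$$2\pi-\frac{2\pi\eta}u+\pi\log\frac1u\le\pi\Big(1+\log\frac1{2\eta}\Big)\qquad(u,\eta>0).\tag{5}$$

**Proof of Theorem C.** Put $\eta=\varepsilon/\pi$, so that $A=2\pi(1-\eta)$. By Proposition 3.1(a), $a(v)\le b(v):=2\pi(v-\eta)$ for all positive $v\in[u,1]$. Since $a\ge0$, we have $u\ge\eta>0$. Now apply Proposition 3.1(b) and (5). ∎

## 4. The length of an exceptional slope

Fix a one-cusped manifold $M$ and an exceptional slope $s$. Identify $M$ with the complement of a small open horocusp in $N$. Write $M(s)=M\cup V$, where $V$ is the filling solid torus.

### 4.1 An essential surface

The next lemma is a version of the construction behind the 6-theorem [Ag1, La]. We prove the exact form that we need. An *essential arc* in a surface is a properly embedded arc that is not parallel into the boundary.

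**Lemma 4.1.** *There are a compact connected orientable surface $F$, a map $\varphi:(F,\partial F)\to(M,\partial M)$, and an integer $n\ge1$ such that:*

1. *$-n\le\chi(F)<0$;*
2. *$n$ of the boundary curves of $F$ map to nonzero multiples of $s$;*
3. *no essential arc of $F$ maps to a path that is homotopic in $M$, rel endpoints, into $\partial M$.*

*Proof.* Consider maps $\varphi:\hat F\to M(s)$, where $\hat F$ is the union of a subsurface $F$ and $n\ge0$ disjoint interior discs, called *caps*. We require $(F,\partial F)$ to map to $(M,\partial M)$ and the caps to map to $V$. Call a curve in $\partial M$ *trivial* if it is null-homotopic in $V$. We allow four types of map.

* **Type 1.** $\hat F$ is a disc whose boundary is nontrivial.
* **Type 2.** $\hat F$ is a sphere and $\varphi$ is not null-homotopic.
* **Type 3.** $\hat F$ is an annulus with both boundary curves nontrivial, and the image of a spanning arc is not homotopic in $M(s)$, rel endpoints, into $V$. This does not depend on the spanning arc.
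* **Type 4.** $\hat F$ is a torus and $\varphi$ is $\pi_1$-injective.

By geometrization, $\pi_1M(s)$ is finite, or $\pi_2M(s)\ne0$, or $\pi_1M(s)$ contains $\mathbb Z^2$. Transversality to the core of $V$ then gives a map of type 1, 2 or 4 respectively. Choose a map of the least type that occurs, and with $n$ least for that type.

Suppose that (3) fails for an essential arc $\alpha$. After a homotopy, a band around $\alpha$ maps into $\partial M$. Remove this band from $F$. Any trivial boundary curve of the result can be capped in $V$, and the choice of cap does not matter because $\pi_2V=0$. There are three cases.

*Case 1: $\alpha$ joins distinct boundary curves.* These curves are not both in $\partial\hat F$, by the definition of type 3. If $\alpha$ joins two caps, merge them and the band into one cap. If it joins a cap to $\partial\hat F$, remove the cap and the band from $\hat F$. The type is unchanged and $n$ decreases, a contradiction.

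*Case 2: $\alpha$ has both ends on one boundary curve and separates $F$.* Each of the two pieces has one new boundary curve. The classes of the new curves in $\pi_1V\cong\mathbb Z$ add up to the class of the old one. A planar piece contains at least one further boundary curve, because $\alpha$ is essential. In particular, in types 1–3 both pieces have fewer boundary curves than $F$.

In type 1, one of the pieces has exactly one nontrivial boundary curve, contradicting the minimality of $n$. In the other types no map of type 1 exists, so no planar piece has exactly one nontrivial boundary curve. We use this as follows.

* In type 2, both new curves are trivial. Capping them splits $\varphi$ into two spheres, and one of these is not null-homotopic.
* In type 3, there are two possibilities. One piece may have two nontrivial curves and the other none; then the first piece gives a map of type 3. Otherwise both pieces have two nontrivial curves. Then a spanning arc of $\hat F$ is a concatenation of spanning arcs of the two new annuli and a path mapping into $V$, so one of the new annuli has type 3.
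* In type 4, one piece is planar and the other has genus one. The new curve of the planar piece is trivial, so both new curves are. Capping the genus-one piece gives a torus with the same induced homomorphism on $\pi_1$.

Each of these contradicts the minimality of $n$.

*Case 3: $\alpha$ has both ends on one boundary curve and does not separate $F$.* Then $\hat F$ is a torus. The band and the adjacent cap form an essential annulus in $\hat F$ that maps into $V$. The complementary annulus has nontrivial boundary curves, by $\pi_1$-injectivity. Its spanning arc is not homotopic into $V$, since otherwise $\varphi_*\pi_1\hat F$ would be cyclic. So there is a map of type 3, contradicting the choice of type.

This proves (3).

No cap boundary is null-homotopic in $\partial M$, since such a cap could be replaced by a disc in $\partial M$, decreasing $n$. This proves (2). It also shows that every boundary curve of $F$ is essential in $\partial M$, and hence in $M$. So $F$ is not a disc.

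The surface $F$ is not closed, because $\pi_2M=0$ and every $\mathbb Z^2$ subgroup of $\pi_1M$ is peripheral, and so has cyclic image in $\pi_1M(s)$. It is not an annulus either. A nontrivial parabolic fixes only one point at infinity, so the spanning arc of an annulus would violate (3). Hence $0>\chi(F)=\chi(\hat F)-n\ge-n$. ∎

### 4.2 Lambda lengths

Consider a complete hyperbolic surface of finite area with a closed horocycle chosen at each cusp. The *lambda length* of a geodesic arc between cusps is $e^{d/2}$, where $d$ is the signed distance along the arc between the chosen horocycles. We use two standard facts, due to Penner [Pe, §§2–3] and Epstein–Penner [EP].

**(P1)** In an ideal triangle with lambda lengths $a,b,c$, the horocyclic arc opposite the side $c$ has length $c/(ab)$. So the three horocyclic arcs have total length
$$h(a,b,c)=\frac a{bc}+\frac b{ca}+\frac c{ab}.$$

**(P2)** There is an ideal triangulation, called *Delaunay*, with the following property. If an edge has lambda length $c$, and the triangles on its two sides have lambda lengths $(a,b,c)$ and $(a',b',c)$, then
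$$\frac{a^2+b^2-c^2}{abc}+\frac{a'^2+b'^2-c^2}{a'b'c}\ge0.\tag{6}$$

Fix a Delaunay triangulation, with lambda lengths $\lambda_F$. For any positive function $\mu$ on its edges, let $\Phi(\mu)$ be the sum over all triangles of $h$ evaluated on the $\mu$-values of the three sides. By (P1), $\Phi(\lambda_F)$ is the total length of the chosen horocycles.

**Lemma 4.2.** *If $0<\mu\le\lambda_F$ on every edge, then $\Phi(\lambda_F)\le\Phi(\mu)$.*

*Proof.* In the variables $\log\mu(e)$, the function $\Phi$ is a sum of exponentials of linear functions, so it is convex. Its partial derivative at $\lambda_F$ with respect to the variable of an edge is minus the left side of (6), so it is nonpositive. A convex function lies above its tangent plane, which gives the inequality. ∎

### 4.3 Proof of Theorem D

Take $F$, $\varphi$ and $n$ from Lemma 4.1, and lift $\varphi$ to universal covers. Each boundary line $p$ of the universal cover of $F$ determines a horoball $B(p)\in\mathcal B$, equivariantly. We regard $p$ as an ideal vertex. Lemma 4.1(3) says:

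$$B(p)\ne B(q)\quad\text{whenever a lift of an essential arc joins $p$ to $q$.}\tag{7}$$

**Pleating.** Choose any ideal triangulation of the interior of $F$. By (7), the three vertices of a lifted triangle determine three distinct horoballs. Their centres span an ideal triangle in $\mathbb H^3$. Gluing copies of these triangles along corresponding sides gives a hyperbolic metric on the interior of $F$. It also gives an equivariant 1-Lipschitz map $\psi$ from the universal cover to $\mathbb H^3$, which is isometric on each triangle.

On the triangles incident to $p$, the level sets of $\rho_{B(p)}\circ\psi$ fit together into horocycles invariant under the stabilizer of $p$. So the metric is complete. At each cusp, choose the horocycle of level 1.

At each of the $n$ cusps in Lemma 4.1(2), one circuit of the horocycle maps to a path of the same length on $\partial B(p)$. The endpoints of this path differ by a nonzero multiple of $s$. Hence the total length of the chosen horocycles is at least $n\ell(s)$.

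If an essential geodesic arc $e$ lifts to a geodesic from $p$ to $q$, then
$$\lambda_F(e)\ge\lambda(B(p),B(q)).\tag{8}$$
To see this, take the two points of the geodesic lying at a large depth $K$ beyond the horocycles at $p$ and $q$. They are at distance $2\log\lambda_F(e)+2K$. Their images lie at depth $K$ in the distinct horoballs $B(p)$ and $B(q)$, so they are at distance at least $d(B(p),B(q))+2K$. Since $\psi$ is 1-Lipschitz, (8) follows.

**Comparison.** Now take a Delaunay triangulation of this hyperbolic surface. It has $-2\chi(F)\le2n$ triangles. Call an edge short or long according to whether its pair $\{B(p),B(q)\}$ is short or long. Put $\mu=1$ on short edges and $\mu=x$ on long edges. Since $x\le e_2$, (8) gives $\mu\le\lambda_F$. By Lemma 4.2,
$$n\,\ell(s)\le\Phi(\mu).\tag{9}$$

A triangle with $i$ long sides contributes $h_i$ to $\Phi(\mu)$, where
$$h_0=3,\qquad h_1=x+\frac2x,\qquad h_2=2+\frac1{x^2},\qquad h_3=\frac3x.$$
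Note that $\delta=\delta(x)=h_1-h_2=(x-1)(x^2-x+1)/x^2\ge0$. For every $i$ we have
$$h_i\le h_2+(2-i)\delta.\tag{10}$$
This is an equality for $i=1,2$. For $i=0$ and $i=3$, the right side minus the left side equals $(x-1)^2(2x-1)/x^2$ and $(x-1)^2(2-x)/x^2$ respectively. Both are nonnegative for $1\le x\le2$.

**Counting.** Cut the surface along its short edges. Consider a piece made of $m$ triangles glued along $j$ long edges. By (10), it contributes at most
$$mh_2+2(m-j)\delta$$
to $\Phi(\mu)$. Its dual graph is connected, with $m$ vertices and $j$ edges. So $m-j\le0$ unless that graph is a tree, in which case $m-j=1$.

In the tree case, the piece lifts to an ideal polygon with $m+2$ short sides, and the interior of the polygon embeds in $F$. Any two vertices of the polygon are joined by a side or a diagonal, which projects to an essential arc of $F$. By (7), the $m+2$ horoballs at the vertices are distinct, so they form a necklace. Lemma 2.1 gives $\operatorname{vol}(M)\le\pi m$, that is, $m\ge k$.

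In all cases, therefore, a piece contributes at most $m(h_2+2\delta/k)$. Summing over the pieces and using (9) gives
$$n\,\ell(s)\le2n\Big(h_2+\frac{2\delta}k\Big).$$
This is Theorem D. ∎

## 5. Proof of Theorem A

The projective line over $\mathbb F_5$ has six points. So among any seven slopes, two have distance a positive multiple of 5 (this is the argument of [Ag1, Lemma 8.2]). Thus
$$e(M)\ge7\ \Longrightarrow\ \Delta(M)\ge5.\tag{11}$$
It remains to derive a contradiction from the assumptions $\operatorname{vol}(M)\ge10$ and $\Delta(M)\ge5$.

Put
$$x=\min(e_2,\sqrt2),\qquad t=\frac1x-\frac x2,\qquad w=\frac1{x^2},\qquad v_0=1-\frac{x^2}4,\qquad\beta=\frac w{v_0}.$$
Then $0\le t\le\frac12$, $v_0\ge\frac12$ and $w-v_0=t^2$. Consequently
$$1\le\beta\le1+2t^2\le\tfrac32.$$
Define $\eta$ by
$$A=2\pi(1+t^2-\eta).$$

**Step 1: we have $\eta>0.057\,\beta$.** Since $10>3\pi$, we have $k\ge4$ in Theorem D. So every exceptional slope has length at most
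$$L=2+x+\frac2x+\frac1{x^2}.$$
By (1), $A\le L^2/5$.

Put $\sigma=1/x+x/2=\sqrt{2+t^2}$, so that $\sigma\le1.4143+0.3536\,t^2$. Using $0\le t\le\frac12$, we obtain
$$L=\frac52+2\sigma+\frac{t^2+\sigma t}2\le5.33+0.71\,t+1.3\,t^2,$$
$$L^2\le28.41+7.57\,t+15.71\,t^2.$$
Therefore
$$\begin{aligned}10\pi(\eta-0.057\beta)&\ge10\pi(0.943+0.886\,t^2)-L^2\\&\ge29.62+27.83\,t^2-L^2\\&\ge1.21-7.57\,t+12.12\,t^2.\end{aligned}$$
The last expression is positive, because $7.57^2<58<4(1.21)(12.12)$.

**Step 2: disjoint discs.** We claim that
$$a(v)\le A-2\pi(1-v)-2\pi(w-v)_+\qquad(v_0\le v\le1),\tag{12}$$
where $r_+=\max(r,0)$. The argument is a disc packing of the kind used in [CM, LM].

There are two $P$-orbits of horoballs forming a short pair with $B_\infty$. At level $v\ge v_0$, their discs have radius $\sqrt{1-v}\le x/2$. By Lemma 2.1 there is no necklace with three beads, so any two of these horoballs form a long pair. By (2), their centres are at least $e_2\ge x$ apart. Hence these open discs are disjoint. This proves (12) if $x=\sqrt2$, because then $w=v_0$.

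If $x=e_2<\sqrt2$, an orbit of long pairs realizing $e_2$ gives two further $P$-orbits of horoballs, of diameter $w$. Their discs have radius $\sqrt{(w-v)_+}\le t$. By (2), their centres are at distance at least $1/x=x/2+t$ from the previous centres, and at least $1/x^2$ from each other. Moreover
$$\frac1{x^2}-2t=\frac{(x-1)(x^2+x-1)}{x^2}\ge0.$$
So we have four disjoint embedded discs in $T\setminus R_v$, which proves (12).

**Step 3: the volume.** Let $u$ be given by Proposition 3.1, and set
$$b(v)=2\pi\Big(v-\eta+\big(\min(v,w)-v_0\big)_+\Big).$$
For $v\ge v_0$, this is the right side of (12). In particular $b(1)=A$. For positive $v$ with $u\le v\le v_0$, Proposition 3.1(a) gives
$$a(v)\le b(v_0)-2\pi(v_0-v)=b(v).$$
Thus $a(v)\le b(v)$ for all positive $v\in[u,1]$. Since $\eta>0$, the function $b$ is negative near 0. So $u>0$, and Proposition 3.1(b) applies. The derivative $b'$ equals $4\pi$ on $(v_0,w)$ and $2\pi$ elsewhere.

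*If $u\le v_0$,* then (5) and Step 1 give
$$\begin{aligned}\operatorname{vol}(M)&\le2\pi-\frac{2\pi\eta}u+\pi\log\frac1u+\pi\log\beta\\&\le\pi\Big(1+\log\frac\beta{2\eta}\Big)\le\pi\Big(1+\log\frac1{0.114}\Big)<9.97.\end{aligned}$$

*If $v_0\le u\le w$,* we drop the negative term in $\eta$ and use $1-v_0/u\le\log(u/v_0)$:
$$\begin{aligned}\operatorname{vol}(M)&\le2\pi+2\pi\Big(1-\frac{v_0}u\Big)+\pi\log\frac1u+\pi\log\frac wu\\&\le2\pi+\pi\log\frac\beta{v_0}\le2\pi+\pi\log3<9.74.\end{aligned}$$

*If $u\ge w$,* then
$$\operatorname{vol}(M)\le2\pi+\frac{2\pi(w-v_0)}u+\pi\log\frac1u.$$
The right side decreases with $u$. At $u=w$ it equals the first bound of the previous case, so it is less than $9.74$.

Each case contradicts $\operatorname{vol}(M)\ge10$. ∎

## 6. Proof of Theorem B

The reduction to manifolds with several cusps follows the approach of [Ag2, §§4–5]. In this section, hyperbolic manifolds are compact, with boundary a union of tori, and have hyperbolic interior of finite volume. We use the following known results.

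**(K1)** By the Jørgensen–Thurston theorem [Th, Chapter 5], removing the Margulis tubes from hyperbolic manifolds of volume less than 10 produces only finitely many homeomorphism types. A finite list of hyperbolic manifolds containing all of them can be computed [Ag2, proof of Theorem 5.4].

**(K2)** The exterior of a finite union of disjoint simple closed geodesics in a hyperbolic manifold is hyperbolic [Ko, Sa].

**(K3)** For a hyperbolic manifold $Y$, there is a finite set $S(Y,T_j)$ of slopes on each boundary torus $T_j$ such that filling all the tori along slopes outside these sets gives a hyperbolic manifold [Th, Theorem 5.8.2]. Such sets can be computed using the 6-theorem, and hyperbolicity of a given filling is decidable [Ag2, proof of Theorem 5.1].

**(K4)** Let $X$ be hyperbolic with at least two boundary tori. If two exceptional slopes on one torus have distance at least 5, the other tori being unfilled, then $X\cong W'$ [GW, Theorem 1.1 and Corollary 1.4]. Each boundary torus of $W'$ has exactly six exceptional slopes [MP, Theorem 1.2], where $W'$ appears as $N(-3/2)$.

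Let $X$ be hyperbolic with boundary tori $T_0,T_1,\dots,T_m$, where $m\ge1$. For $j\ge1$ define the finite set
$$E_j(X,T_0)=S(X,T_j)\ \cup\ \bigcup_sS(X(s),T_j).$$
The union is over those $s\in S(X,T_0)$ for which $X(s)$ is hyperbolic.

**Lemma 6.1.** *Let $M$ be obtained by filling each $T_j$, $j\ge1$, along a slope $q_j\notin E_j(X,T_0)$. If $M(s)$ is not hyperbolic, then $X(s)$ is not hyperbolic.*

*Proof.* By (K3) applied to $X$, we have $s\in S(X,T_0)$. If $X(s)$ were hyperbolic, then (K3) applied to $X(s)$ would show that $M(s)$ is hyperbolic. ∎

We now construct a collection $\mathcal X$ of pairs $(X,T_0)$. Start with the manifolds listed in (K1), with every choice of boundary torus $T_0$. Whenever $(X,T_0)\in\mathcal X$, $j\ge1$, $q\in E_j(X,T_0)$ and $X(q)$ is hyperbolic, add $(X(q),T_0)$ to $\mathcal X$. Each step offers finitely many choices and reduces the number of boundary tori. So $\mathcal X$ is finite and computable. Let $\mathcal L$ be the set of one-cusped manifolds occurring in it.

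Let $M$ be one-cusped with $\Delta(M)\ge5$. By Theorem A, $\operatorname{vol}(M)<10$. By (K1), some $(X,T_0)\in\mathcal X$ is the exterior of a possibly empty geodesic link in $M$, with $T_0=\partial M$. Choose such a pair for which the link has the fewest components.

If the link is empty, then $M\in\mathcal L$. Otherwise $M=X(q_1,\dots,q_m)$, where the $q_j$ are the meridians of the link. Each $X(q_j)$ is the exterior of a smaller geodesic link in $M$, so it is hyperbolic by (K2). Minimality therefore forces $q_j\notin E_j(X,T_0)$ for every $j$. By Lemma 6.1, every exceptional slope of $M$ is exceptional for $X$. By (K4), $X\cong W'$ and $e(M)\le6$.

We have shown that a one-cusped manifold with $\Delta(M)\ge5$ either belongs to the finite set $\mathcal L$, or is a filling of $W'$ with $e(M)\le6$. This proves part 1.

By (11), every one-cusped manifold with $e(M)\ge7$ belongs to $\mathcal L$. By (K3), the exceptional slopes of each member of $\mathcal L$ can be computed. This proves part 2. ∎
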